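# The Craw–Ishii problem for noncommutative crepant resolutions, for surfaces, and in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be a noncommutative crepant resolution of a Gorenstein threefold. We prove that every projective crepant resolution, with any prescribed polarisation, is a fine moduli space of stable $\Lambda$-modules. We also prove Ishii's conjecture for all finite subgroups of $\mathrm{GL}_2$. Finally, we show that the Craw–Ishii statement fails in every sufficiently large dimension, even for elementary abelian $2$-groups.

## 1. Introduction

We work over $\mathbb C$. For a finite group $G\subset \mathrm{GL}_n$, a *$G$-constellation* is an equivariant sheaf on $\mathbb C^n$ whose sections form the regular representation. Let $\mathcal M_\theta$ be King's moduli space of $\theta$-semistable $G$-constellations [Ki, CI]. Let $Y_\theta$ be the normalisation of the closure of the locus of free orbits in $\mathcal M_\theta$.

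### Previous results

Ishii, Ito and Nolla de Celis [IIN] proved that, for $N\lhd G\subset\mathrm{SL}_3$, the iterated Hilbert scheme $G/N\text{-Hilb}(N\text{-Hilb}\,\mathbb C^3)$ is some $\mathcal M_\theta$. This is a case of the Craw–Ishii conjecture, which says that every projective crepant resolution of $\mathbb C^3/G$ is some $\mathcal M_\theta$. The strongest results I know of are the following.

* Yamagishi [Y2] proved the conjecture for all finite $G\subset \mathrm{SL}_3$. The abelian case is due to Craw and Ishii [CI], whose argument also realises every ample class [I, §2.2].
* Van den Bergh [VdB] constructed *some* crepant resolution as a moduli space from a three-dimensional noncommutative crepant resolution. *Every* projective crepant resolution is known to arise for consistent dimer models [IU] and for complete local compound Du Val singularities [W]. See [T] for recent results on tilting bundles when the fibres have dimension at most one.
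* Ishii [I] conjectured a description of the spaces $\mathcal M_\theta$ for $G\subset\mathrm{GL}_2$. He proved one implication in general, and the other for abelian groups and for groups without reflections. Dihedral reflection groups were treated by Capellan [Ca] and Nimura [N].
* Yamagishi [Y1] obtained partial positive results for abelian groups in higher dimension.

### New results

Let $X$ be a normal Gorenstein quasi-projective threefold. A *noncommutative crepant resolution* (NCCR) is an algebra $\Lambda=\mathcal End(M)$, with $M$ reflexive of rank $r>0$, which is Cohen–Macaulay and whose stalks have finite global dimension. It then has global dimension $3$ over affine open sets [VdB, §4].

We use coherent right modules. For $P\in D^b(\Lambda)$ put $\operatorname{rk}P=\operatorname{rank}_{\mathcal O_X}(P)/r$. A *constellation* is a finite-length module $F$ with $\chi(P,F)=\operatorname{rk}P$ for all $P$. In particular $\dim F=r$.

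A *stability parameter* is a class $\theta=\sum\theta_i[P_i]\in K(\Lambda)_{\mathbb Q}$ of rank zero, where the $P_i$ can be taken locally projective. Put $\theta(A)=\chi(\theta,A)$. A constellation is *stable* (resp. *semistable*) if $\theta>0$ (resp. $\theta\geq0$) on its nonzero proper submodules. The parameter is *generic* if the two notions agree. The *polarisation* of a family $\mathcal U$ is $\bigotimes_i\det\mathcal Hom_\Lambda(P_i,\mathcal U)^{\theta_i}$.

**Theorem A.** *Let $\Lambda$ be any NCCR of $X$, let $f:Y\to X$ be any projective crepant resolution, and let $L$ be any $f$-ample line bundle. There are a vector bundle $\mathcal E$ on $Y$ and a generic parameter $\theta$ such that:*

1. *$Rf_*\mathcal End\,\mathcal E=\Lambda$, and $\Phi=Rf_*\mathcal Hom(\mathcal E,-)$ is an equivalence $D^b(Y)\to D^b(\Lambda)$;*
2. *$Y$ is the fine moduli space of $\theta$-stable constellations, with universal family $\mathcal E^\vee$ and polarisation $L$.*

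Suppose a finite group $G$ acts faithfully on a smooth quasi-projective threefold $V$, with stabilisers acting on tangent spaces with determinant one. Then $\mathcal O_V\rtimes G$ is an NCCR of $V/G$, and our definitions agree with those of [I, §6]. So every projective crepant resolution of $V/G$ is a moduli space of $G$-constellations on $V$. The case $V=\mathbb C^3$ contains Yamagishi's theorem. Our proof does not use that theorem, and it involves no wall-crossing.

**Corollary.** *Let $N\subset\mathrm{SL}_3$ be finite.*

1. *Every normal projective crepant partial resolution of $\mathbb C^3/N$ is some $Y_\theta$.*
2. *Let $G\subset \mathrm{GL}_3$ be a finite group normalising $N$. Every projective crepant resolution of $\mathbb C^3/N$ to which the action of $G$ lifts is $\mathcal M_\theta$ for a $G$-invariant generic $\theta$.*

An invariant generic parameter is the input to the iterated construction of [IIN, §2] and [I, §7]. That construction can therefore start from any invariant projective crepant resolution.

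For $G\subset\mathrm{GL}_2$ with quotient map $\pi$, define the boundary $B$ on $\mathbb C^2/G$ by $K_{\mathbb C^2}=\pi^*(K+B)$. For a resolution $\tau:S\to \mathbb C^2/G$, write $K_S+B_S=\tau^*(K+B)$. The resolution is dominated by the *maximal resolution* exactly when $B_S\geq0$.

**Theorem B** (Ishii's conjecture). *For every finite $G\subset\mathrm{GL}_2$, a resolution of $\mathbb C^2/G$ is isomorphic to $\mathcal M_\theta$ for a generic $\theta$ if and only if it is dominated by the maximal resolution.*

**Theorem C.** *Let $G_n$ be the group of diagonal matrices in $\mathrm{SL}_n$ with entries $\pm1$. For every sufficiently large $n$, the quotient $\mathbb C^n/G_n$ has a projective crepant resolution which is not isomorphic to $Y_\theta$ for any $\theta$, generic or not.*

The proof of Theorem C gives no explicit bound on $n$. We do not settle dimension four, or Jung's conjecture for $\mathrm{GL}_3$ [J].

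## 2. Proof of Theorem A

We construct $\mathcal E$ away from finitely many fibres, and then choose an extension which maximises a numerical invariant. This is in the spirit of Langton's elementary modifications and of the optimal extensions of Chen and Sun [CS].

Crepancy gives $f^!\mathcal O_X=\mathcal O_Y$, and Grauert–Riemenschneider vanishing gives $Rf_*\mathcal O_Y=\mathcal O_X$. Let $T\subsetneq Y$ be closed, and let $j$ be the inclusion of its complement. For a torsion-free sheaf $\mathcal G$ we have $\mathcal H^1_T\mathcal G=j_*j^*\mathcal G/\mathcal G$ and $H^1_T(\mathcal G)=H^0(\mathcal H^1_T\mathcal G)$.

Suppose $X$ is localised at a point of codimension $d\ge2$, and $T$ is the closed fibre. For coherent $\mathcal A$, Grothendieck duality and local duality identify the Matlis dual of $H^{d-1}(Y,\mathcal A)$ with
$$\operatorname{Ext}^1_T(\mathcal A,\mathcal O_Y)=\operatorname{Hom}(\mathcal A,\mathcal H^1_T\mathcal O_Y).\tag{2.1}$$

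### 2.1. Away from finitely many fibres

Put $\mathcal E_0=(f^*M)^{\vee\vee}$. The following argument goes back to Artin and Verdier [AV].

**Lemma 2.1.** *There is a finite set $\Sigma\subset X$ such that, over $X^\circ=X\setminus\Sigma$, the fibres have dimension at most one, $\mathcal E_0$ is locally free, and $Rf_*\mathcal End\,\mathcal E_0=\Lambda$.*

*Proof.* These conditions are open on $X$ and hold in codimension one. It suffices to check them after localising at a point of codimension two. Then $Y$ is a regular surface, so $\mathcal E_0$ is locally free and the closed fibre $T$ has dimension at most one.

Generators of $M$ give a map $\mathcal O_Y^k\to\mathcal E_0$ with cokernel of finite length. Since $H^1(\mathcal O_Y)=0$ and all $H^2$ vanish, we get $H^1(\mathcal E_0)=0$. Also $H^0(\mathcal E_0)$ surjects onto $H^0(Y\setminus T,\mathcal E_0)=M$. Hence $\mathcal H^1_T\mathcal E_0$ has no nonzero sections.

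Any map $\mathcal E_0\to\mathcal H^1_T\mathcal E_0$ therefore kills $\mathcal O_Y^k$. Its image then has finite length, so it is zero. Thus $H^1_T(\mathcal End\,\mathcal E_0)=0$. This gives $H^0(\mathcal End\,\mathcal E_0)=\Lambda$, and (2.1) gives $H^1(\mathcal End\,\mathcal E_0)=0$. ∎

### 2.2. The optimal extension

Put $Z=f^{-1}(\Sigma)$, let $j:Y^\circ=Y\setminus Z\to Y$ be the inclusion, and put $\mathcal V=j_*j^*\mathcal E_0$. A *lattice* is a coherent subsheaf of $\mathcal V$ which equals $\mathcal V$ on $Y^\circ$.

Call a coherent sheaf *vertical* if it is supported on finitely many fibres. For such a sheaf define
$$\mu(Q)=\chi(Q\otimes L)-\chi(Q),\qquad \nu(Q)=\mu(Q\otimes L)-\mu(Q).$$
Both are additive and integer-valued. We have $\mu(Q)=0$ if $\dim Q=0$, $\mu(Q)>0$ if $\dim Q=1$, and $\nu(Q)>0$ if $\dim Q=2$.

**Proposition 2.2.** *There is a unique lattice $\mathcal E$ with the following properties, and it is reflexive.*

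* **(Q)** *Every vertical quotient of $\mathcal E$ has $\mu\geq0$.*
* **(S)** *Every nonzero coherent subsheaf of $\mathcal V/\mathcal E$ has $\mu<0$.*

*Proof.* For torsion-free sheaves $\mathcal G,\mathcal G'$ identified over $Y^\circ$, put
$$\mu(\mathcal G':\mathcal G)=\mu\bigl(\mathcal G'/(\mathcal G\cap\mathcal G')\bigr)-\mu\bigl(\mathcal G/(\mathcal G\cap\mathcal G')\bigr).$$
We first bound $\mu(\mathcal E:\mathcal E_0)$ from above as $\mathcal E$ runs over all lattices.

Let $E_1,\dots,E_e$ be the two-dimensional components of $Z$. A fixed complete flag in the generic fibre of $\mathcal V$ filters each lattice, with rank-one torsion-free factors $\operatorname{gr}_k\mathcal E$. Put $\mathcal L_k=(\operatorname{gr}_k\mathcal E_0)^{\vee\vee}$. Then $(\operatorname{gr}_k\mathcal E)^{\vee\vee}=\mathcal L_k(D_k)$ with $D_k\in\bigoplus\mathbb ZE_i$.

Let $\mathcal G_k$ be the largest subsheaf of $\mathcal L_k$ agreeing with $\operatorname{gr}_k\mathcal E_0$ on $Y^\circ$. Then $\operatorname{gr}_k\mathcal E\subset\mathcal G_k(D_k)$, with vertical quotient of dimension at most one. By additivity,
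$$\mu(\mathcal E:\mathcal E_0)\le \text{const}+\sum_kq_k(D_k),\qquad q_k(D)=\mu(\mathcal G_k(D):\mathcal G_k).\tag{2.2}$$

The sheaf $Q=\mathcal G_k(E_i)/\mathcal G_k$ has rank one on $E_i$, so
$$q_k(D+E_i)-q_k(D)=\mu(Q(D))=\mu(Q)+L\cdot D\cdot E_i.$$
Hence $q_k(D)-\frac12L\cdot D^2$ is linear in $D$.

The form $L\cdot D^2$ is negative definite. To see this, take a general very ample surface which is a positive multiple of $L$ modulo $f^*\operatorname{Pic}X$. It meets the $E_i$ in nonzero curves without common components, and $f$ contracts these curves. Now apply negative definiteness of contracted curves on a surface.

By (2.2), the integer $\mu(\mathcal E:\mathcal E_0)$ attains a maximum, and only finitely many tuples $(D_k)$ occur among maximisers. Choose a maximiser for which the sum of all coefficients of the $D_k$ is largest. Passing to its reflexive hull does not decrease $\mu$ or change the $D_k$, so we may assume it is reflexive.

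Maximality gives (Q) for quotients supported on $Z$. Quotients supported on other fibres have dimension at most one, so they satisfy (Q) too.

For (S), let $\mathcal E'\supsetneq\mathcal E$ be a lattice. Since $\mathcal E$ is reflexive, $\mathcal E'/\mathcal E$ has dimension two, so $\mathcal E'$ has a larger coefficient sum. Thus $\mathcal E'$ is not a maximiser, and $\mu(\mathcal E'/\mathcal E)<0$.

If $\mathcal E$ and $\mathcal E'$ both satisfy (Q) and (S), the image of $\mathcal E\to\mathcal V/\mathcal E'$ must vanish. By symmetry $\mathcal E=\mathcal E'$. ∎

By filtering, (Q) and (S) also hold for quotients of $\mathcal E^{\oplus k}$ and subsheaves of $(\mathcal V/\mathcal E)^{\oplus k}$. They persist when $X$ is replaced by an open subset.

### 2.3. Proof of part (1)

The statement is local on $X$, so assume $X$ is affine. Let $Y'\supset Y^\circ$ be the locus where $\mathcal E$ is locally free. Its complement is finite, since $\mathcal E$ is reflexive on a smooth threefold. Put $\mathcal A=\mathcal End\,\mathcal E$.

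We claim that
$$\operatorname{Hom}_{Y'}(\mathcal E,\mathcal V/\mathcal E)=0.\tag{2.3}$$
The image of such a map extends to a vertical quotient $Q$ of $\mathcal E$ on $Y$. It also extends to a coherent subsheaf $Q'\subset\mathcal V/\mathcal E$. These sheaves are isomorphic off a finite set, so $\mu(Q)=\mu(Q')$. By (Q) and (S), $Q'=0$, which proves the claim.

On $Y'$ we have
$$\mathcal Hom(\mathcal E,\mathcal V/\mathcal E)=\mathcal H^1_Z\mathcal A=\mathcal Hom(\mathcal A,\mathcal H^1_Z\mathcal O_Y).$$
So (2.3) gives $H^1_{Z\cap Y'}(Y',\mathcal A)=0$. Using Lemma 2.1, reflexivity of $\mathcal A$, and the Cohen–Macaulay property of $\Lambda$, we obtain
$$H^0(Y,\mathcal A)=\Lambda,\qquad H^1(Y',\mathcal A)\subset H^1(X^\circ,\Lambda)=H^2_\Sigma(\Lambda)=0.$$
An extension of reflexive sheaves which splits on $Y'$ splits on $Y$. Hence $\operatorname{Ext}^1_Y(\mathcal E,\mathcal E)=0$.

The sheaf $\mathcal H^1_Z\mathcal O_Y$ has no nonzero subsheaf of finite length. So (2.3) also gives $\operatorname{Hom}_Y(\mathcal A,\mathcal H^1_Z\mathcal O_Y)=0$. By (2.1) and Lemma 2.1, $H^2(Y,\mathcal A)=0$.

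The exact sequence
$$0\to H^1(\mathcal A)\to\operatorname{Ext}^1(\mathcal E,\mathcal E)\to H^0(\mathcal Ext^1(\mathcal E,\mathcal E))\to H^2(\mathcal A)$$
now shows that $H^1(\mathcal A)=0$, and that the finite-length sheaf $\mathcal Ext^1(\mathcal E,\mathcal E)$ vanishes. Since $\mathcal E$ has local projective dimension at most one, this sheaf is $\mathcal Ext^1(\mathcal E,\mathcal O_Y)\otimes\mathcal E$. Therefore $\mathcal E$ is locally free. As the fibres have dimension at most two, $R\Gamma(\mathcal A)=\Lambda$.

It follows that the left adjoint $\Psi=-\otimes^{\mathbf L}_\Lambda\mathcal E$ of $\Phi$ is fully faithful. If $\Phi C=0$, Grothendieck duality gives $R\operatorname{Hom}(C,\mathcal E)=0$, so $C$ has no nonzero maps to the image of $\Psi$.

Consequently the counit $\Psi\Phi\mathcal O_y\to\mathcal O_y$ is the inclusion of a direct summand. This summand is nonzero and $\mathcal O_y$ is indecomposable, so every $\mathcal O_y$ lies in the image of $\Psi$. Thus $\Phi C=0$ implies $R\operatorname{Hom}(C,\mathcal O_y)=0$ for all $y$, and hence $C=0$. So $\Phi$ is an equivalence. ∎

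### 2.4. Proof of part (2)

The modules $F_y=\Phi\mathcal O_y=\mathcal E^\vee|_y$ are constellations, because $\chi(\Phi C,F_y)=\chi(C,\mathcal O_y)=\operatorname{rk}\Phi C$. For a small rational $\varepsilon>0$ put
$$\xi=([L]-1)+\varepsilon([L]-1)^2,\qquad\theta=\Phi(\xi^\vee).$$
Then $\theta(A)=\mu(\Psi A)+\varepsilon\nu(\Psi A)$ for every finite-length module $A$. The polarisation of the family $\mathcal E^\vee$ is $\det\xi=L$.

**Each $F_y$ is stable.** Let $A$ be a finite-length module supported at $f(y)$. Over an affine neighbourhood of $f(y)$, a projective resolution represents $\Psi A$ by a complex
$$\mathcal P_3\to\mathcal P_2\to\mathcal P_1\to\mathcal P_0$$
in degrees $-3,\dots,0$, whose terms are summands of some $\mathcal E^{\oplus k}$. Its cohomology is vertical. We note three facts.

* $H^{-3}(\Psi A)=0$, since $\mathcal P_3$ is torsion-free.
* $\mu(H^0(\Psi A))\ge0$, by (Q).
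* $H^{-2}(\Psi A)$ is zero or has $\mu<0$.

For the last fact, write $H^{-2}(\Psi A)=\mathcal K/\mathcal P_3$ with $\mathcal K$ torsion-free. On $Y^\circ$ this quotient has dimension at most one, so it vanishes there. It therefore embeds in $(\mathcal V/\mathcal E)^{\oplus k}$, and (S) applies.

Now let $0\ne A\subsetneq F_y$ and $A'=F_y/A$. The triangle $\Psi A\to\mathcal O_y\to\Psi A'$ gives $H^{-2}(\Psi A)=0$ and $H^{-1}(\Psi A)=H^{-2}(\Psi A')$. Hence
$$\mu(\Psi A)=\mu(H^0(\Psi A))-\mu(H^{-2}(\Psi A'))\ge0.$$

If equality holds, then $\Psi A$ is a nonzero sheaf with $\mu=0$, so it has dimension zero or two. Dimension zero would give $\dim A\ge r$, which is impossible. Thus either $\mu(\Psi A)\geq1$, or $\mu(\Psi A)=0$ and $\nu(\Psi A)>0$.

The number $\nu(\Psi A)$ is bounded independently of $y$ and $A$. Indeed, it is a fixed linear combination of numbers $\dim\operatorname{Hom}(P,A)\in[0,\operatorname{rk}P]$, with $P$ locally projective. So all $F_y$ are stable when $\varepsilon$ is small.

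**There are no other semistable constellations.** We argue as in [BKR, §8]. Suppose $F$ is semistable and is not isomorphic to any $F_y$. Since $F_y$ is stable of the same dimension, $\operatorname{Hom}(F,F_y)=\operatorname{Hom}(F_y,F)=0$. By Serre duality, $\operatorname{Hom}^i(\Psi F,\mathcal O_y)=0$ for all $y$ and all $i\notin\{1,2\}$.

So $\Psi F$ is locally a complex of vector bundles in degrees $-2,-1$. Its cohomology is torsion, so $\Psi F=Q[1]$ for a vertical sheaf $Q$. For $k\gg0$ we get the contradiction
$$1=\chi(\Phi L^{-k},F)=-\chi(Q\otimes L^k)\le0.$$
In particular, $\theta$ is generic.

**Families.** Apply $\Psi$ to a flat family of stable constellations over a scheme $T$ of finite type. The resulting complex on $Y\times T$ has derived fibres of the form $\mathcal O_y$, so it is a $T$-flat sheaf [Br, Lemma 4.3]. Its support is proper over $T$ and its fibres have length one. It is therefore a line bundle on the graph of a morphism $T\to Y$. Applying $\Phi$ shows that the family is the pullback of $\mathcal E^\vee$, up to a line bundle on $T$. ∎

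## 3. Proofs of the Corollary and Theorem B

We use the following fact. For $G\subset\mathrm{SL}_3$, every projective $\mathbb Q$-factorial terminal crepant model of $\mathbb C^3/G$ is smooth. Indeed, one such model is smooth [BKR], any two are connected by flops, and threefold flops preserve smoothness [Ko].

*Proof of the Corollary.* (1) A partial resolution $Y_1$ is dominated by a projective crepant resolution $Y$. Let $\ell$ be the pullback to $Y$ of an ample class on $Y_1$.

There are finitely many chambers $C$ whose moduli space is $Y$. On each closure $\overline C$ the polarisation is linear in $\theta$, so its image is a closed rational polyhedral cone. By Theorem A these cones cover the ample classes. Hence one of them contains $\ell$.

For a corresponding rational $\theta\in\overline C$, the birational morphism $Y\to Y_\theta$ given by variation of GIT pulls an ample class back to $\ell$. Thus $Y_\theta\cong Y_1$.

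(2) Choose $L$ and $\Sigma$ to be $G$-invariant. The sheaf $M$, which is the direct image of $\mathcal O_{\mathbb C^3}$, is $G$-equivariant. By uniqueness in Proposition 2.2, $G$ preserves $\mathcal E$. So $\Psi$ commutes with $G$, and $\theta$ is invariant. ∎

*Proof of Theorem B.* Necessity is proved in [I, §4]. Suppose $B_S\ge0$. As in [I], embed $G$ in $\mathrm{SL}_3$ by $g\mapsto(g,\det g^{-1})$. This identifies $\mathbb C^3$ equivariantly with the total space of $\omega_{\mathbb C^2}$. Let $W_0$ be the total space of $\omega_S$.

An invariant section $\sigma$ of $\omega_{\mathbb C^2}^{-k}$, with $k\geq0$, descends to a rational section on $\mathbb C^2/G$ with $\operatorname{div}\sigma-kB\ge0$. Therefore
$$\operatorname{div}_S\sigma=\tau^*(\operatorname{div}\sigma-kB)+kB_S\ge0.$$
So invariant functions on $\mathbb C^3$ are regular on $W_0$, and we obtain a birational morphism $W_0\to\mathbb C^3/G$.

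This morphism is crepant. Indeed, the total space of the canonical bundle of a smooth surface carries a canonical nowhere vanishing $3$-form, and these forms are compatible with étale maps.

Embed $W_0$ as an open subset of a smooth variety $\overline W$ projective over $\mathbb C^3/G$. The divisor $D$ of the $3$-form on $\overline W$ is effective, exceptional and disjoint from $W_0$. Run the minimal model program over $\mathbb C^3/G$ [KM]. Each contracted curve has negative intersection with the current transform of $D$, so it lies in the support of that transform. Hence no step changes $W_0$.

At the end the transform of $D$ is nef, so it is zero by the negativity lemma. We obtain a projective crepant resolution $W$ containing $W_0$ as an open subset.

By Theorem A, or by [Y2], $W\cong\mathcal M_\theta(\mathbb C^3)$ over $\mathbb C^3/G$ for a generic $\theta$. By [I, §§2.3, 4], $\mathcal M_\theta(\mathbb C^2)$ is a closed subscheme of $W$ and is a resolution of $\mathbb C^2/G$. It is therefore the strict transform of $\mathbb C^2/G$.

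The zero section $S\subset W_0$ is proper over $\mathbb C^3/G$, so it is closed in $W$. It too is this strict transform. Thus $S\cong\mathcal M_\theta(\mathbb C^2)$. ∎

## 4. Proof of Theorem C

It suffices to exclude isomorphisms over $X=\mathbb C^n/G_n$. An abstract isomorphism induces an automorphism of $X$, by taking global functions. This lifts to the universal cover of the smooth locus, and so to an automorphism of $\mathbb C^n$ normalising $G_n$. Such an automorphism permutes the spaces $Y_\theta$.

### 4.1. The resolutions

The toric variety $X$ is given by the positive orthant in the lattice $\{v\in\mathbb Z^n:\sum v_i\text{ even}\}$. Its projective toric crepant resolutions correspond to regular unimodular triangulations of
$$\Delta=\{v\ge0:\textstyle\sum v_i=2\}.$$

The lattice points of $\Delta$ are the vectors $e_{ij}=e_i+e_j$. We view them as edges of a graph on $\{1,\dots,n\}$, with loops allowed. A set of $n$ such vectors is independent exactly when each component of its graph has a single cycle, of odd length. With $k$ components the determinant is $\pm2^k$. So the simplex is unimodular exactly when the graph is connected.

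Write $\{1,\dots,n\}=A\sqcup B$, and put $\Pi=\operatorname{conv}\{e_{xj}:x\in A,\ j\in B\}$. A *rectangle* is a tuple $R=(x,x';j,k)$ with $x,x'\in A$ and distinct $j,k\in B$. For a matrix $c\in\mathbb R^{A\times B}$ put
$$c[R]=c_{xj}-c_{xk}-c_{x'j}+c_{x'k}.$$

**Lemma 4.1.** *For every $c$ there is a regular unimodular triangulation $T$ of $\Delta$ such that $\Pi$ is a union of simplices, and $e_{xj},e_{x'k}$ span an edge whenever $c[x,x';j,k]>0$.*

*Proof.* Order $A$ before $B$. Cutting $\Delta$ by the hyperplanes $\sum_{i\in I}v_i=1$, for all intervals $I$, gives the standard unimodular alcove triangulation. Use only the intervals contained in $A$ or in $B$. This gives a regular subdivision into lattice polytopes, with $\Pi$ as a cell.

Refine it by taking upper faces for the heights $c$, extended by zero. Then refine by generic heights. The result $T$ is a regular triangulation. It has the required edges, because a rectangle with $x\neq x'$ spans a square face of $\Pi$.

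Let $\Gamma$ be the graph of a maximal simplex. By symmetry, assume the simplex lies in $\{\sum_{A}v_i\le1\}$, so that $\Gamma$ has no edge or loop inside $A$. Collapse $A$ to one vertex $*$. The image of the simplex lies in an alcove for $\{*\}\sqcup B$. The graph of that alcove is connected and has a single odd cycle $C$.

Every odd cycle of $\Gamma$ maps to an odd closed walk, which must traverse all of $C$. In particular $C$ is not the loop at $*$, so it has a vertex in $B$. All odd cycles of $\Gamma$ pass through this vertex. Hence $\Gamma$ is connected. ∎

### 4.2. What a stability parameter must satisfy

The characters of $G_n$ are indexed by pairs $\pm\sigma$ with $\sigma\in\{\pm1\}^n$. The McKay quiver has an arrow of type $i$ from $\pm\sigma$ to $\pm\sigma^i$, where $\sigma^i$ is obtained by flipping the $i$th sign. For a real function $g$ on the cube, put
$$\theta(g)=\sum_{\rho=\pm\sigma}\theta(\rho)\,\frac{g(\sigma)+g(-\sigma)}2.$$

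We recall the description of $Y_\theta$ from [CMT], which does not require genericity. The semi-invariants of weight $k\theta$ are spanned by monomials in the arrows, that is, by nonnegative integer flows with divergence $k\theta$. On the orbit through a general point $z$, such a monomial has value $z^p$, where $p_i$ is the total flow on arrows of type $i$.

Thus $Y_\theta$ is the toric variety of the polyhedron $P_\theta$ of vectors $p$ arising from nonnegative real flows with divergence $\theta$. For $v\geq0$, linear programming duality gives
$$\psi(v):=2\min_{p\in P_\theta}\langle v,p\rangle=\max\{\theta(g):|g(\sigma)-g(\sigma^i)|\le2v_i\text{ for all }\sigma,i\}.\tag{4.1}$$

Write $s_x$ and $t_j$ for the coordinates of $\sigma$ indexed by $A$ and $B$. An even function of $s_x,t_j$ is a constant plus a multiple of $s_xt_j$. Hence
$$a_{xj}:=\psi(e_{xj})=|\theta(s_xt_j)|.$$

Suppose $Y_\theta$ is the resolution given by a triangulation $T$ as in Lemma 4.1. Then the concave function $\psi$ has the cones of $T$ as its maximal domains of linearity. So, for $v$ in the cone over $\Pi$,
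$$\psi(v)=\max\Bigl\{\sum y_{xj}a_{xj}:y\ge0,\ \sum y_{xj}e_{xj}=v\Bigr\},\tag{4.2}$$
and for every rectangle $R$,
$$c[R]>0\ \Longrightarrow\ a[R]>0.\tag{4.3}$$

Now fix $|B|=54$ and enumerate $\mathbb Q^B$. Let $A_m$ consist of the first $m$ vectors, and put $c_{xj}=x_j$. Lemma 4.1 gives a resolution in dimension $n=m+54$.

Suppose that, for infinitely many $m$, this resolution is $Y_{\theta^m}$ for some $\theta^m$. We derive a contradiction, which proves Theorem C. Write $a^m$ for the corresponding matrices.

### 4.3. The matrices $a^m$ approximate $c$

**Lemma 4.2.** *After positive rescaling of the $\theta^m$, we have $a^m[R]\to c[R]$ for every rectangle $R$ with rows in $\mathbb Q^B$.*

*Proof.* We first show that $c[R]>c[R']$ implies $a^m[R]>a^m[R']$ for large $m$.

Suppose $R=(x,x';j,k)$ and $R'=(z,z';j,l)$ with $k\ne l$. For any rows $w,w'$ we have an identity of linear forms:
$$[R]-[R']=[x,w;j,k]+[w',x';j,k]+[w,z;j,l]+[z',w';j,l]+[w,w';l,k].$$
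Choose $w,w'\in\mathbb Q^B$ so that the first four terms take small positive values on $c$. Then the fifth is also positive, and (4.3) applies to all five.

The case of a common second column follows from $[x,x';j,k]=[x',x;k,j]$. For general $R,R'$, interpolate by rectangles with decreasing $c$-values, changing one column at a time.

Now fix $R_0$ with $c[R_0]=1$, and rescale so that $a^m[R_0]=1$. Subdividing the segment between its two rows writes a rectangle as a sum of any prescribed number of rectangles with equal $c$-values.

Let $p,q$ be positive integers, and compare the $p$ pieces of $R$ with the $q$ pieces of $R_0$. If $c[R]>p/q$, then eventually $a^m[R]>p/q$. If $c[R]<p/q$, then eventually $a^m[R]<p/q$. Applying this to $R$ and to the rectangle with its rows swapped proves the lemma. ∎

Pass to a subsequence so that, for each $x$, the vector of signs of $(\theta^m(s_xt_j))_{j\in B}$ is eventually constant. Count zero as positive. This colours $\mathbb Q^B$ with finitely many colours, so one colour class has a subset $D$ which is dense in an open ball $\Omega\subset\mathbb R^B$.

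Replacing some coordinates $t_j$ by $-t_j$ does not affect (4.1). We may therefore assume
$$\theta^m(s_xt_j)=a^m_{xj}\qquad\text{for }x\in D\text{ and }m\gg0.$$

### 4.4. Monotone test functions

Let $\Gamma\subset\{1,\dots,q\}\times B$ be a bipartite graph, with signs $s_1,\dots,s_q$ and $t_j$ on its non-isolated vertices. A *$\Gamma$-move* flips the sign at a vertex which currently agrees with all its neighbours.

For rows $x^1,\dots,x^q\in\mathbb R^B$ put
$$\delta_\Gamma(x^1,\dots,x^q)=\max_y\sum y_{ij}x^i_j-\sum_{(i,j)\in\Gamma}x^i_j.$$
Here $y\ge0$ has the same row and column sums as the $0/1$ matrix of $\Gamma$. The function $\delta_\Gamma$ is Lipschitz, and it is unchanged by adding a constant to a row or a column. It vanishes if every edge of $\Gamma$ picks out a maximal entry of its column.

**Lemma 4.3.** *Let $g$ be a function of the signs on $\Gamma$ which never decreases under a $\Gamma$-move. For distinct $x^1,\dots,x^q\in D$, substitute $s_i=s_{x^i}$. Then*
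$$\limsup_m\theta^m(g)\le\|g\|_\infty\,\delta_\Gamma(x^1,\dots,x^q).$$

*Proof.* Put $K=\|g\|_\infty$ and $Q=\sum_{(i,j)\in\Gamma}s_it_j$. At a vertex of degree $d$, a move decreases $Q$ by $2d$ and increases $g$ by an amount in $[0,2K]$. A flip which is neither a move nor the reverse of one changes $Q$ by at most $2d-4$ in absolute value.

So every flip at this vertex changes $KQ+g$ by at most $2Kd$ in absolute value. By (4.1), $\theta^m(KQ+g)\le K\psi(v)$, where $v$ is the degree vector of $\Gamma$. By (4.2), $\theta^m(g)$ is at most $K\delta_\Gamma$ evaluated on the corresponding rows of $a^m$. Since $\delta_\Gamma$ depends continuously on the rectangle values, Lemma 4.2 finishes the proof. ∎

Let $\mathcal F$ be the space of functions on $\{\pm1\}^B$ which vanish at the two constant vectors $\pm\mathbf 1$. Suppose $F\in\mathcal F$ depends only on the $t_j$ with $j\in J\subset B$. Then $(s_1-s_2)F$ vanishes before and after every move of the complete graph $\{1,2\}\times J$. Lemma 4.3 gives, for $x,x'\in D$,
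$$\limsup_m|\theta^m((s_x-s_{x'})F)|\le C\|F\|_\infty\max_{j,k\in J}|(x-x')_j-(x-x')_k|,\tag{4.4}$$
with an absolute constant $C$.

Fix $x_0\in D$. After passing to a further subsequence, the limits
$$h_x(F)=\lim_m\theta^m((s_x-s_{x_0})F)$$
exist for all $x\in D$ and $F\in\mathcal F$. By (4.4), $h$ extends to a Lipschitz map $\Omega\to\mathcal F^*$.

By Rademacher's theorem, $h$ is differentiable at some $z\in\Omega$. By (4.4) and Lemma 4.2, its derivative $H:\mathbb R^B\to\mathcal F^*$ satisfies:

* **(a)** $H(\mathbf 1)=0$;
* **(b)** $H(e_j)(F)=0$ if $F$ does not depend on $t_j$;
* **(c)** $H(d)(t_j-t_k)=d_j-d_k$.

### 4.5. An inequality from three rows

Take any partition $B=B_1\sqcup B_2\sqcup B_3$ into sets of size $18$, with indices modulo $3$. Let $\alpha_k(t)$ be the proportion of plus signs in $B_k$, and let $\beta_k$ be the indicator of $0<\alpha_k<1$. Define
$$U_k=\beta_1\beta_2\beta_3\,(\alpha_{k+2}-\alpha_{k+1}),\qquad F_k=\beta_{k+2}\,|\alpha_{k+2}-\alpha_{k+1}|\,\bigl(1_{\alpha_k=1}-1_{\alpha_k=0}\bigr).$$
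Then $\sum U_k=0$. Both $F_k$ and $F_k+U_k$ are nondecreasing in each $t_j$ with $j\in B_k$. Both vanish when $t$ is constant on $B_{k+2}$.

Let $\pi_k=s_k-\operatorname{maj}(s_1,s_2,s_3)$, where $\operatorname{maj}$ is the majority sign. So $\pi_k=2s_k$ if $s_k$ differs from both other signs, and $\pi_k=0$ otherwise. Let $\Gamma_k$ join row $k$ to all of $B$, row $k+1$ to $B_{k+1}\cup B_{k+2}$, and row $k+2$ to $B_{k+2}$.

Neither $-\pi_k(F_k+U_k)$ nor $\pi_{k+1}F_k$ decreases under a $\Gamma_k$-move. There are three cases.

* A move at a row requires $t$ to be constant on $B_{k+2}$, so both functions stay zero.
* A move in $B_{k+1}\cup B_{k+2}$ requires $s_k=s_{k+1}$, so both functions again stay zero.
* A move at $j\in B_k$ changes $t_j$ from $s_k$ to $-s_k$. The claim follows from monotonicity in $t_j$, since $s_k\pi_k\ge0\ge s_k\pi_{k+1}$.

The sum of these six functions is the negative of
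$$(s_2-s_1)U_2+(s_3-s_1)U_3+\sum_k(s_k-s_{k+1})F_k.$$
By Lemma 4.3 and continuity, there is a constant $C'$ such that all $x^1,x^2,x^3\in\Omega$ satisfy
$$(h_{x^2}-h_{x^1})(U_2)+(h_{x^3}-h_{x^1})(U_3)+\sum_k(h_{x^k}-h_{x^{k+1}})(F_k)\ge-C'\sum_k\delta_{\Gamma_k}(x^1,x^2,x^3).$$

Take $x^1=z$, $x^2=z-\lambda1_{B_1}$ and $x^3=z+\lambda1_{B_3}$, with $\lambda>0$ small. Modulo row and column constants, the rows $k,k+1,k+2$ are $0$, $-\lambda1_{B_k}$ and $-\lambda1_{B_k\cup B_{k+1}}$. The graph $\Gamma_k$ picks out the zero entries, so every $\delta_{\Gamma_k}$ vanishes.

Divide by $\lambda$, let $\lambda\to0$, and use (a). For every partition we obtain
$$H(1_{B_1})(U_2)\le H(1_{B_3})(U_3)+\sum_kH(1_{B_k})(F_k).\tag{4.5}$$

### 4.6. The contradiction

Conditions (a)–(c) and the family of inequalities (4.5) are convex and invariant under permutations of $B$. After averaging, we may assume that $H$ is equivariant for these permutations.

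Shapley's uniqueness argument [S] now determines $H$. Put $u_j=(1+t_j)/2$. The space $\mathcal F$ is spanned by the functions $t_j-t_k$ and
$$f_J=\prod_{j\in J}u_j-\frac1{|J|}\sum_{j\in J}u_j,\qquad |J|\ge2.$$
By (b), $H(e_j)(f_J)=0$ for $j\notin J$. For $j\in J$ these values are equal by symmetry, and they sum to zero by (a). So they all vanish, and (c) determines $H$.

Start at $-\mathbf 1$ and flip all the signs in a uniformly random order. Let $\operatorname{Sh}_j(F)$ be the expected increment of $F$ when $t_j$ is flipped. The map $e_j\mapsto\frac12\operatorname{Sh}_j$ is equivariant and satisfies (a)–(c), so it equals $H$. With $S_k=\sum_{j\in B_k}\operatorname{Sh}_j$, inequality (4.5) becomes
$$S_1(U_2)\le S_3(U_3)+\sum_kS_k(F_k).\tag{4.6}$$

Let $l\ne k$. At the first flip in $B_k$ the expectation of $\alpha_l$ is $1/19$. At the last flip in $B_k$ the expectation of $1-\alpha_l$ is $1/19$. At the flip of a given $j\in B_k$, the probability that $\beta_l=0$ is $2/19$. We now estimate the terms of (4.6).

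* Exchanging $B_1$ and $B_2$ negates $U_3$. So $S_3(U_3)=0$.
* Among flips in $B_k$, only the first and last change $F_k$, each by at most $|\alpha_{k+2}-\alpha_{k+1}|$. So $S_k(F_k)\le4/19$.
* Each flip in $B_1$ increases $U_2=\beta_1\beta_2\beta_3(\alpha_1-\alpha_3)$ by $\beta_2\beta_3/18$, apart from a loss of at most $\alpha_3$ at the first flip and at most $1-\alpha_3$ at the last. So $S_1(U_2)\ge1-\frac4{19}-\frac2{19}=\frac{13}{19}$.

Thus (4.6) gives $\frac{13}{19}\le\frac{12}{19}$, a contradiction. This proves Theorem C. ∎
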